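\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\def\F{{\mathbb F}}
\def\eps{\varepsilon}
\def\Rvm{R_{\rm vm}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
}

\title{Linear codes and the erasure list decoding capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

If a fraction~$p$ of the symbols of a codeword is erased, then the best a decoder can do
is to list all codewords that agree with the remaining symbols. The capacity for this
problem is $1-p$: there are codes of rate $1-p-\eps$ all of whose lists have size
$O(1/\eps)$, whatever the length~\cite{G}. These codes are not linear. For linear codes
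the known upper bound is $\exp(O(1/\eps))$~\cite{G,DJX}, and a {\it random\/} linear code
does have exponentially large lists~\cite{GN}. The lower bound for {\it all\/} linear codes
supplied by the Plotkin bound for generalized Hamming weights~\cite{CLZ,HKLY} is only of
order $1/\eps$, and we are not aware of a superpolynomial one in the literature.
Moreover, well chosen linear codes can be much better than random ones: over fields of
size about $\eps^{-2}$, algebraic geometry codes have lists of size one~\cite{TVZ}.
This leads to the question whether linear codes over a fixed field can approach the capacity
with lists of size polynomial in $1/\eps$.

We prove that they cannot. For fixed $q$ and~$p$, every sufficiently long linear code
over~$\F_q$ of rate at least $1-p-\eps$ has a list of size at least
$$
\exp\Bigl(\bigl(\tfrac12-o(1)\bigr)\ln^2\frac1\eps\Bigr),\qquad \eps\to0
$$
(Theorem~\ref{tfixed}). Thus the superpolynomial loss is caused by linearity itself, and no
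construction avoids it. A version with explicit constants (Theorem~\ref{tuniform}) gives
lists of size $\exp(\Omega(\ln^2(1/\eps)))$ for all fields of size at most $\eps^{-1+\eta}$,
where $\eta>0$ is fixed. We do not determine the optimal list size, which remains between
this quasipolynomial and $\exp(O(1/\eps))$.

The proof has two ingredients, both classical in the study of generalized
weights~\cite{W,CLZ,HKLY,ABL}: puncturing a code on the support of a subcode, and the
averaging over cosets that underlies the Hamming and Elias--Bassalygo bounds. Our
contribution is the analysis of their repeated use near capacity. There the punctured codes
have rate close to~$1$, and each new dimension of the list costs only a fraction of order
$1/\ln(1/\eps)$ of the redundancy that is left.

As consequences, we obtain a superpolynomial lower bound for list recovery of linear codes
from erasures, and a subexponential bound for representable matroids without a minor
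consisting of many loops and many coloops. In the last subsection we consider the analogous
problem for symmetric matrices, where the same scheme gives less: it lowers the base in
the exponential upper bound for the vertex-minor Ramsey numbers of~\cite{AFFMP} from $2$ to~$3/2$.

\section{Codes and erasures}\label{scodes}

\subsection{Lists and supports}

Let the alphabet~$A$ be a vector space of dimension~$b\ge1$ over a finite field~$\F_\lambda$.
We write
$$
q=|A|=\lambda^b,\qquad Q=\ln q.
$$
Unless stated otherwise, a {\it code\/} on an $n$-element set~$E$ is an
$\F_\lambda$-subspace $C\subset A^E$. It is {\it linear\/} if $b=1$, so that $A=\F_q$.
The case $b>1$ is needed only for list recovery. We put $k=\log_q|C|$. The {\it rate\/}
of~$C$ is $k/n$, and its {\it redundancy\/} is $n-k$. The {\it support\/} of a word is the
set of its nonzero coordinates, and its {\it weight\/} is the size of the support.

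For $X\subset E$, let $C_X$ be the subcode formed by the codewords with support in~$X$.
When the symbols in~$X$ are erased, the codewords compatible with what is left
form a coset of~$C_X$.

\begin{definition}
The {\it list size\/} of~$C$ for $h$ erasures is
$$
L(C,h)=\max_{X\subset E,\ |X|\le h}|C_X|.
$$
\end{definition}

The list size does not increase when $C$ is replaced by a subcode. For a linear code, the
inequality $L(C,h)\ge q^r$ says that the $r$th generalized Hamming weight of~$C$,
in the sense of~\cite{W}, is at most~$h$.

\begin{example}
Here is the Plotkin argument mentioned in the introduction. Let $C$ be a linear code of rate
$1-p-\eps$. Any set of $n-k+u$ coordinates supports a subcode of dimension~$u$. A random
$r$-dimensional subspace of this subcode vanishes at a given coordinate with probability at
least $(q^{u-r}-1)/(q^u-1)$. Fix~$r$ and let $u$ grow slowly with~$n$. We get an
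$r$-dimensional subcode supported on at most $(1-q^{-r}+o(1))(p+\eps)n$ coordinates.
For large~$n$ this is less than $pn$ provided that $q^r<(p+\eps)/\eps$.
Hence $L(C,pn)\ge p/(q\eps)$.
\end{example}

\subsection{Puncturing}

The code $C^X$ obtained by {\it puncturing\/}~$C$ on~$X$ is the image of~$C$ under the
projection $A^E\to A^{E\setminus X}$. We call the number
$$
g(X)=n-k-|X|
$$
the {\it gap\/} of~$X$. If the rate is $1-p-\eps$, then a set of $pn$ coordinates has
gap~$\eps n$.

\begin{proposition}\label{ppuncture}
The code $C^X$ has length $k+g(X)$ and has $q^{g(X)}|C_X|$ cosets in $A^{E\setminus X}$.
For every $Z\subset E\setminus X$,
$$
|C_{X\cup Z}|=|C_X|\cdot|(C^X)_Z|.
$$
\end{proposition}

{\bf Proof.} The length is $n-|X|=k+g(X)$. The kernel of the projection $C\to C^X$
is~$C_X$, so $|C^X|=q^k/|C_X|$, which gives the number of cosets. The preimage of
$(C^X)_Z$ under this projection is $C_{X\cup Z}$, which gives the last formula.

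\section{Subcodes of small support}

\subsection{Words of small weight in a coset}

\begin{proposition}\label{pball}
For integers $1\le t\le N$, there are at least $(qN/2t)^t$ words of weight at most~$t$
in~$A^N$.
\end{proposition}

{\bf Proof.} Choose $t$ disjoint blocks of $u=\lfloor N/t\rfloor\ge1$ coordinates each.
There are $(1+(q-1)u)^t$ words that have at most one nonzero symbol in each block and vanish
outside the blocks. Since
$$
1+(q-1)u-\frac q2(u+1)=\Bigl(\frac q2-1\Bigr)(u-1)\ge0
$$
and $u+1>N/t$, this number is at least $(qN/2t)^t$.

\medskip

For $j=1$, the next statement is a form of the Hamming bound. For larger~$j$ it is the
Elias--Bassalygo averaging; compare~\cite{CLZ}.

\begin{proposition}\label{pcoset}
Let $D\subset A^N$ be a code with $I$ cosets, and let $j\ge1$ and $1\le t\le N$ be integers
such that $(qN/2t)^t\ge\lambda^jI$. Then there is a set~$Z$ of at most $(j+1)t$ coordinates
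with $|D_Z|\ge\lambda^j$.
\end{proposition}

{\bf Proof.} By Proposition~\ref{pball}, some coset of~$D$ contains at least $\lambda^j$
words of weight at most~$t$. Their affine span over~$\F_\lambda$ has dimension at least~$j$,
so we can choose affinely independent words $v_0,\dots,v_j$ among them. Let $Z$ be the union
of their supports. The differences $v_1-v_0,\dots,v_j-v_0$ are linearly independent
and belong to~$D_Z$.

\subsection{Enlarging a set of erasures}

Return to the code~$C$, and put $m=\min(k,n-k)$. We assume that $m>0$. It is convenient to
measure gaps on a logarithmic scale.

\begin{definition}
The {\it height\/} of a set $X\subset E$ with positive gap is
$$
y(X)=\ln\frac{m}{2q\,g(X)}.
$$
\end{definition}

The height depends only on $|X|$ and increases with it.

\begin{proposition}\label{pstep}
Let $X\subset E$ have gap $g>0$ and height~$y$. Let $j\ge1$ and $1\le t\le g$ be integers
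such that
\begin{equation}\label{estep}
t(y+2Q)\ge(g+j)Q+\ln|C_X|.
\end{equation}
Then there is a set $X'\supset X$ with
$$
g(X')\ge g-(j+1)t,\qquad |C_{X'}|\ge\lambda^j|C_X|.
$$
\end{proposition}

{\bf Proof.} By Proposition~\ref{ppuncture}, the code $D=C^X$ has length $N=k+g$ and has
$I=q^g|C_X|$ cosets. We have $N\ge m$ and $t\le g\le N$. Therefore,
$$
\Bigl(\frac{qN}{2t}\Bigr)^t\ge\Bigl(\frac{qm}{2g}\Bigr)^t=e^{t(y+2Q)}
\ge q^{g+j}|C_X|\ge\lambda^jI.
$$
Take the set $Z\subset E\setminus X$ given by Proposition~\ref{pcoset}, and put $X'=X\cup Z$.
The gap decreases by $|Z|\le(j+1)t$, and $|C_{X'}|=|C_X|\cdot|D_Z|$ by
Proposition~\ref{ppuncture}.

\begin{remark}
The square of the logarithm in our bounds has the following origin. For large~$y$ one can
take $t$ close to $gQ/y$. One step then raises the height by about $(j+1)Q/y$, so it raises
the {\it square\/} of the height by a bounded amount. The erasures allowed at distance~$\eps$
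from the capacity are exhausted only at height about $\ln(1/\eps)$.
\end{remark}

\section{Lower bounds for the list size}

\subsection{Linear codes over an arbitrary finite field}

\begin{theorem}\label{tuniform}
Let $C$ be a linear code of length~$n$ and dimension~$k$ over~$\F_q$, where $0<k<n$,
and let $s\ge16\ln^2n$ be an integer. Put
$$
Y=\ln\frac{\min(k,n-k)}{2qs}.
$$
If $Y\ge8\sqrt{\ln q}$, then
$$
L(C,n-k-s)\ge\exp(Y^2/32).
$$
\end{theorem}

{\bf Proof.} Suppose the contrary. Then
\begin{equation}\label{econtrary}
\ln|C_X|<Y^2/32\quad\text{whenever}\quad g(X)\ge s.
\end{equation}
Note that $Q\ge\ln2>0.69$, whence $Y>6.6$, and that
\begin{equation}\label{esize}
Y+8Q\le8(Y+Q)=8\ln\frac m{2s}\le8\ln n.
\end{equation}
Put $\theta=1+8Q/Y$. We first prove the following assertion.

\medskip

{\it If $\theta s\le g(X)\le se^{Y/2}$, then there is a set $X'\supset X$ such that
$g(X')\ge g(X)/\theta$ and $|C_{X'}|\ge q|C_X|$.}

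\medskip

Write $g=g(X)$. The height of~$X$ is $y=Y-\ln(g/s)\ge Y/2$. Take
$$
t=\left\lceil\frac{(g+1)Q+Y^2/32}{Y/2+2Q}\right\rceil.
$$
By~(\ref{econtrary}), inequality~(\ref{estep}) holds with $j=1$. Further,
$$
t\le\frac{2gQ}{Y+4Q}+\frac12+\frac Y{16}+1,
\qquad\text{so that}\qquad
g-2t\ge\frac{gY}{Y+4Q}-\Bigl(\frac Y8+3\Bigr).
$$
Using $g\ge s\ge16\ln^2n$ and~(\ref{esize}), we obtain
$$
\frac{gY}{Y+4Q}-\frac g\theta=\frac{4gQY}{(Y+4Q)(Y+8Q)}\ge QY\ge\frac Y8+3;
$$
the last inequality holds because $(0.69-0.125)\cdot6.6>3$. Hence $g-2t\ge g/\theta$.
In particular $t\le g$, and the assertion follows from Proposition~\ref{pstep}.

Now choose any set~$X_0$ with gap $\lfloor se^{Y/2}\rfloor$. It exists, since
$se^{Y/2}\le se^Y=m/2q\le n-k$. For $Y>6.6$ we have $e^{Y/2}-e^{0.45Y}>1$, and so
$g(X_0)\ge se^{0.45Y}$. Put
$$
r=\left\lfloor\frac{0.45\,Y^2}{8Q}\right\rfloor.
$$
Then $\theta^r\le e^{8Qr/Y}\le e^{0.45Y}$, that is, $g(X_0)\ge\theta^rs$. We can therefore
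apply the assertion $r$ times and get sets $X_0\subset X_1\subset\dots\subset X_r$ with
$$
\theta^{r-i}s\le g(X_i)\le se^{Y/2},\qquad |C_{X_i}|\ge q^i.
$$
The last of these sets has gap at least~$s$. Since $Q\le Y^2/64$, it satisfies
$$
\ln|C_{X_r}|\ge rQ\ge\frac{0.45\,Y^2}8-Q\ge\Bigl(\frac9{160}-\frac1{64}\Bigr)Y^2>\frac{Y^2}{32}.
$$
This contradicts~(\ref{econtrary}), and the theorem is proved.

\begin{corollary}\label{cfield}
Let $0<p<1$ and $0<\eta<1$. If $\eps$ is sufficiently small in terms of $p$ and~$\eta$, and
$n$ is sufficiently large in terms of~$\eps$, then every linear code of length~$n$ and rate
at least $1-p-\eps$ over a field of size $q\le\eps^{-1+\eta}$ satisfies
$$
L(C,pn)\ge\exp\Bigl(\frac{\eta^2}{33}\ln^2\frac1\eps\Bigr).
$$
\end{corollary}

{\bf Proof.} Passing to a subcode, we may assume that $k=\lceil(1-p-\eps)n\rceil$.
Put $s=n-k-\lfloor pn\rfloor$. Then $|s-\eps n|\le1$, so $16\ln^2n\le s\le2\eps n$ for
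large~$n$. For small~$\eps$, the ratio $\min(k,n-k)/n$ is bounded below by a positive number
depending only on~$p$. Hence $Y\ge\eta\ln(1/\eps)-c$, where $c$ depends only on~$p$.
Since $\ln q\le\ln(1/\eps)$, the condition $Y\ge8\sqrt{\ln q}$ holds for small~$\eps$,
and Theorem~\ref{tuniform} gives the required bound.

\begin{remark}
A polynomial restriction on~$q$ is necessary here. If $q$ is a square and
$\eps>1/(\sqrt q-1)$, then by~\cite{TVZ} there are arbitrarily long linear codes over~$\F_q$
of rate at least $1-p-\eps$ and minimum distance greater than~$pn$. For these codes
$L(C,pn)=1$.
\end{remark}

\subsection{Codes over a fixed alphabet}

A step with $j=1$ spends $2t$ erasures on one dimension, while a step with large~$j$ spends
only slightly more than~$t$ on each. This accounts for the constant in the next theorem.
It applies to all the codes of Sec.~\ref{scodes}; for linear codes, $b=1$.

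\begin{theorem}\label{tfixed}
Fix $A=\F_\lambda^b$, $0<p<1$, and $c<1/(2b)$. If $\eps$ is sufficiently small, and $n$ is
sufficiently large in terms of~$\eps$, then every $\F_\lambda$-subspace $C\subset A^n$ of
rate at least $1-p-\eps$ satisfies
$$
L(C,pn)\ge\exp\Bigl(c\,\ln^2\frac1\eps\Bigr).
$$
\end{theorem}

{\bf Proof.} Choose $0<\delta<1$ with $(1-\delta)^2/(2b)>c$, and an integer~$j$ with
$j/(j+1)\ge1-\delta$. Put $a=(j+1)Q$ and
$$
\varphi(y)=y-\ln(1-a/y),\qquad y>a.
$$
As $y\to\infty$, the difference $\varphi(y)^2-y^2$ tends to~$2a$. Fix $y_0>a$ such that
\begin{equation}\label{ephi}
\varphi(y)^2-y^2\le\frac{2a}{1-\delta}\quad\text{for all}\quad y\ge y_0.
\end{equation}
None of these choices depends on $\eps$ or~$n$.

Passing to a subcode, we may assume that $|k-(1-p-\eps)n|\le1$. Let $s$ and~$Y$ be the gap
and the height of a set of $\lfloor pn\rfloor$ coordinates. Then $|s-\eps n|\le2$. For
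small~$\eps$ and large~$n$ we have $Y=\ln(1/\eps)+O(1)$, where the implied constant depends
only on $p$ and~$q$. In particular, we may assume that $Y>y_0+1$. We may also assume that
$\ln L(C,pn)\le\ln^2(1/\eps)$, since otherwise there is nothing to prove.

Consider a set~$X$ with gap~$g$ and height~$y$, where $y_0\le y\le Y$. Then $g\ge s$ and
$\ln|C_X|\le\ln^2(1/\eps)$. Take $t=\lfloor gQ/y\rfloor$. We have $t\le g$ because $y>Q$, and
$$
t(y+2Q)-gQ\ge\frac{2gQ^2}y-(y+2Q)\ge\frac{2sQ^2}Y-(Y+2Q).
$$
For fixed~$\eps$, the right-hand side tends to infinity with~$n$. Thus, for large~$n$ and
for all such~$X$, we have $t\ge1$ and inequality~(\ref{estep}) holds.
Proposition~\ref{pstep} gives a set $X'\supset X$ with $|C_{X'}|\ge\lambda^j|C_X|$ and
$g(X')\ge g(1-a/y)>0$. Consequently $y\le y(X')\le\varphi(y)$, and by~(\ref{ephi})
$$
y(X')^2\le y^2+\frac{2a}{1-\delta}.
$$

The empty set has negative height. Adding one element to a set of height less than~$Y$
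raises the height by at most $\ln(1+1/s)<1$. So there is a set~$X_0$ with
$y_0\le y(X_0)\le y_0+1$. Starting from it, we can make
$$
r=\left\lfloor\frac{(1-\delta)\bigl(Y^2-(y_0+1)^2\bigr)}{2a}\right\rfloor
$$
steps of the above kind, since the heights of all the sets obtained stay between $y_0$
and~$Y$. The last set has at most $pn$ elements. As $\ln\lambda=Q/b$, we conclude that
$$
\ln L(C,pn)\ge rj\ln\lambda\ge\frac{(1-\delta)^2}{2b}\bigl(Y^2-(y_0+1)^2\bigr)-j\ln\lambda.
$$
For small~$\eps$, this exceeds $c\ln^2(1/\eps)$, which proves the theorem.

\medskip

Table~\ref{tlists} shows what is now known for long binary codes of rate $1-p-\eps$,
with $p$ fixed.

\begin{table}[h]
\begin{center}
\begin{tabular}{l|l|l}
codes&list size&reference\\
\hline some nonlinear codes&at most $O(1/\eps)$&\cite{G}\\
\hline random linear codes&$\exp(\Theta(1/\eps))$&\cite{G,GN}\\
\hline all linear codes&at least $\exp((\frac12-o(1))\ln^2(1/\eps))$&Theorem~\ref{tfixed}\\
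\end{tabular}
\end{center}
\caption{List sizes at distance $\eps$ from the capacity}\label{tlists}
\end{table}

\subsection{List recovery from erasures}

In list recovery from erasures, the decoder receives sets $S_1,\dots,S_n\subset\F_q$. All but
at most $pn$ of them have at most~$\ell$ elements, and the task is to list the codewords
in $S_1\times\dots\times S_n$. The capacity is $(1-p)(1-\log_q\ell)$. Over prime fields,
random linear codes are shown in~\cite{DMRR} to approach it with lists of size $O(1/\eps)$
in the range of parameters considered there. For input lists that can be additive
subgroups, exponential lower bounds are known for random linear codes~\cite{GLMRSW,DMRR}.
A lower bound for all linear codes is known in a different regime, that of list recovery
from errors near the Singleton bound~\cite{LS}. Theorem~\ref{tfixed} gives one over a
fixed field.

\begin{corollary}
Fix $0<p<1$, a field~$\F_q$ of characteristic~$\lambda$, and a power $\ell<q$ of~$\lambda$.
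There is $c>0$ with the following property. If $\eps$ is sufficiently small and $n$ is
sufficiently large in terms of~$\eps$, then every linear code $C\subset\F_q^n$ of rate at least
$(1-p)(1-\log_q\ell)-\eps$ has at least $\exp(c\ln^2(1/\eps))$ codewords in some product
$S_1\times\dots\times S_n$ as above.
\end{corollary}

{\bf Proof.} Let $W\subset\F_q$ be an additive subgroup of order~$\ell$. Put $A=\F_q/W$,
let $D\subset A^n$ be the image of~$C$, and let $K=C\cap W^n$ be the kernel of the map $C\to D$.
Given a set~$X$ of at most $pn$ coordinates, take $S_i=\F_q$ for $i\in X$ and $S_i=W$
otherwise. This product contains $|K|\cdot|D_X|$ codewords of~$C$.

If $|K|\ge\exp(\ln^2(1/\eps))$, we are done. Otherwise $|K|$ is bounded independently of~$n$.
Since $\log_q|A|=1-\log_q\ell$, for large~$n$ the rate of~$D$ over the alphabet~$A$ is at least
$1-p-\eps'$, where $\eps'=2\eps/(1-\log_q\ell)$. The code~$D$ is an $\F_\lambda$-subspace,
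and it remains to apply Theorem~\ref{tfixed} with $\eps'$ in place of~$\eps$.

\section{Matroids and graphs}

\subsection{Loops and coloops in representable matroids}

Let $U_{s,s}\oplus U_{0,j}$ denote the matroid consisting of $s$ coloops and $j$ loops.
Matroids without such a minor are called {\it $(s,j)$-uniform\/} in~\cite{D}, where it is proved
that only finitely many of them are simple, cosimple and representable over a given
finite field.

\begin{theorem}
Let $N$ be sufficiently large in terms of~$q$. Every $\F_q$-representable matroid whose
rank and corank are at least~$N$ has a minor $U_{s,s}\oplus U_{0,j}$ with
$$
s\ge\sqrt N,\qquad j\ge\frac{\ln^2N}{288\ln q}.
$$
In particular, for fixed~$q$, a $(j,j)$-uniform $\F_q$-representable matroid has rank or
corank at most $\exp(O(\sqrt j\,))$.
\end{theorem}

{\bf Proof.} Contracting elements of a basis and deleting elements outside it, we may assume
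that the rank and the corank are both equal to~$N$. Represent the matroid by an $N\times2N$
matrix, and let $C$ be the kernel of this matrix. It is a linear code of length~$2N$ and
dimension~$N$, and $\dim C_X=|X|-{\rm rank}(X)$ for every set~$X$.

Put $s=\lceil\sqrt N\,\rceil$. For large~$N$, we have $s\ge16\ln^2(2N)$ and
$$
Y=\ln\frac N{2qs}\ge\frac13\ln N\ge8\sqrt{\ln q}.
$$
By Theorem~\ref{tuniform}, there is a set~$X$ with $|X|\le N-s$ such that
$j=\dim C_X\ge\ln^2N/(288\ln q)$. Contract a maximal independent subset of~$X$. The other
$j$ elements of~$X$ become loops, and the rank remains at least~$s$. Keep these loops and
$s$ independent elements, and delete everything else. The result is $U_{s,s}\oplus U_{0,j}$.
The last assertion follows, since $\sqrt N$ exceeds $\ln^2N/(288\ln q)$ for large~$N$.

\subsection{Symmetric matrices and vertex-minors}

The last theorem says that pivoting can create a large zero block in any large matrix
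over a finite field. There is a counterpart of this problem for adjacency matrices of graphs.
{\it Local complementation\/} at a vertex~$v$ replaces the subgraph induced on the neighbors
of~$v$ by its complement. Two graphs are {\it locally equivalent\/} if they are related by a
sequence of such operations. The {\it vertex-minor Ramsey number\/} $\Rvm(j)$ is the
least~$n$ such that every graph on~$n$ vertices is locally equivalent to a graph having
an independent set of size~$j$. It is proved in~\cite{AFFMP} that
$\Omega(j^2)\le\Rvm(j)\le2^j-1$, and it is conjectured there that the growth is polynomial.

A graph on $n$ vertices determines a self-dual additive code of length~$n$ over~$\F_4$.
We use two known facts about the minimum distance~$d$ of this code. First, the graph is locally
equivalent to a graph with a vertex of degree $d-1$~\cite{DP}. Second,
$d\le2\lfloor n/6\rfloor+2$ unless $n\equiv5\pmod6$, in which case
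$d\le2\lfloor n/6\rfloor+3$~\cite{RS}. In both cases $d\le n/3+2$.

\begin{proposition}
For all $j\ge1$, we have $\Rvm(j)\le8(3/2)^{j-1}-7$.
\end{proposition}

{\bf Proof.} Consider a graph on $n=\lceil(3\Rvm(j)+6)/2\rceil$ vertices. Replacing it by a
locally equivalent one, we may assume that it has a vertex~$v$ of degree at most $n/3+1$.
The subgraph~$H$ induced on the vertices distinct from~$v$ and not adjacent to it has at
least $2n/3-2\ge\Rvm(j)$ vertices. So some sequence of local complementations at vertices
of~$H$ creates an independent set of size~$j$ in~$H$. Performed in the whole graph, these
operations act on~$H$ in the same way and do not change the neighborhood of~$v$. Adding~$v$,
we obtain an independent set of size $j+1$. Hence
$\Rvm(j+1)+7\le\frac32(\Rvm(j)+7)$, and the statement follows from $\Rvm(1)=1$.

\medskip

This argument repeats the scheme of Theorem~\ref{tuniform}, but every code occurring in it
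is self-dual and so has rate~$1/2$. The saving that came from rates close to~$1$ is therefore
lost. The resulting bound is still exponential, and the conjecture of~\cite{AFFMP} remains open.

\end{document}
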